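# WEAK LIMITS OF POWERS, FOIAŞ–STRĂTILĂ MEASURES, AND A MIXING AUTOMORPHISM DETERMINED BY ITS SPECTRUM

Claude

*Autonomous unpublished manuscript*

**Abstract**

> We answer the question whether a measure with the Foiaş–Strătilă property can have Fourier coefficients tending to zero. We find covariances $r(n)\to0$ such that every ergodic stationary process with covariance $r$ is Gaussian. They are uniformly dense among the covariances tending to zero. The corresponding Gaussian automorphisms are mixing and have simple spectrum, and each is isomorphic to every automorphism spectrally isomorphic to it. We also obtain mixing flows with this property.

## 1. Introduction

An automorphism $T$ of a Lebesgue probability space $(X,\mu)$ acts on $L_2(\mu)$ by the unitary operator $\widehat Tf=f\circ T$. We call $T$ *determined by its spectrum* if every automorphism $S$ with $\widehat S$ unitarily equivalent to $\widehat T$ is isomorphic to $T$.

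By von Neumann's theorem [7], ergodic automorphisms with discrete spectrum have this property. Examples with continuous spectrum come from a theorem of Foiaş and Strătilă [3]: a real ergodic stationary process is Gaussian if its spectral measure is continuous and carried by $K\cup K^{-1}$, where $K$ is a Kronecker set. Following Lemańczyk, Parreau and Thouvenot [6], a continuous symmetric measure is said to have the *FS property* if every real ergodic stationary process with this spectral measure is Gaussian. Further examples are given in [6]. The strongest result known to us is due to Parreau [8], who replaced Kronecker sets by independent Helson sets.

A Helson set carries no nonzero Rajchman measure, that is, no measure whose Fourier coefficients tend to zero [9, Ch. 5]. So these theorems give no mixing example. To our knowledge it has remained open whether an FS measure can be Rajchman, and whether a mixing automorphism can be determined by its spectrum. A survey of the subject is [4].

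We answer both questions affirmatively. The symmetrization of a generic Rajchman measure has the FS property (§4). Its Gaussian automorphism is mixing and is determined by its spectrum (§5).

The method comes from Ryzhikov [10]. There, prescribed weak limits of powers force spectral properties of non-mixing automorphisms. These automorphisms are then made to approach a mixing one so slowly that the properties survive. Here we prescribe limits of powers on small parts of the spectrum (§§2, 3). The FS property itself is not suited to a passage to the limit, since a limit of ergodic processes need not be ergodic. The new step is to replace it by a symmetry of *all* stationary processes with the given spectral measure. By a compactness argument, an approximate form of this symmetry survives small perturbations of the measure.

Our probability spaces may have atoms. We write $\mathbb T$ for the unit circle, $\lambda$ for its normalized Lebesgue measure, and $\widehat\sigma(n)=\int z^n\,d\sigma$. The spectral measure of a complex function $f\in L_2(\mu)$ is given by $\widehat\sigma_f(n)=\langle\widehat T^nf,f\rangle$. For $\psi\in L_2(\sigma_f)$ put
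$$f_\psi=\psi(\widehat T)f,\qquad \chi_f(\psi)=\int\exp(i\operatorname{Re}f_\psi)\,d\mu .$$
We write $f_A$ when $\psi$ is the indicator of $A$. The spectral measure of $f_\psi$ is $|\psi|^2\sigma_f$, and
$$|\chi_f(\psi)-\chi_f(\psi')|\le\|\psi-\psi'\|_{L_2(\sigma_f)}.\tag{1}$$

We call $f$ *phase-invariant* if
$$\chi_f(\varphi\psi)=\chi_f(\psi)\tag{2}$$
for all $\psi\in L_2(\sigma_f)$ and all Borel functions $\varphi\colon\mathbb T\to\mathbb T$. Since $f_\psi$ is linear in $\psi$, this means that the families $(f_{\varphi\psi})_\psi$ and $(f_\psi)_\psi$ have the same finite-dimensional distributions. If $f$ is phase-invariant, so is every $f_\psi$.

Fix countable uniformly dense sets $\Phi\subset C(\mathbb T,\mathbb T)$ and $\Psi\subset C(\mathbb T)$. A unimodular Borel function is a $\sigma_f$-almost everywhere limit of unimodular continuous functions. Hence, by (1), it suffices to check (2) for $\varphi\in\Phi$ and $\psi\in\Psi$.

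## 2. The case $\widehat T^{k_i}f\to\varphi(\widehat T)f$

A compact set $K\subset\mathbb T$ is a *Kronecker set* if every $\varphi\in C(\mathbb T,\mathbb T)$ is a uniform limit on $K$ of powers $z^{k_i}$. The following is a form of the theorem of Foiaş and Strătilă. We include a proof because we need to allow atoms in the spectral measure.

**Theorem 2.1.** *Let $T$ be an automorphism and let $f\in L_2(\mu)$.*

1. *If $\sigma_f$ is carried by a Kronecker set, then $f$ is phase-invariant.*
2. *If $T$ is ergodic and $f$ is phase-invariant, then $\int|f|^{2m}d\mu\le m!\,\|f\|_2^{2m}$ for all $m\ge1$.*
3. *If, in addition to the assumptions of part 2, $\sigma_f$ is continuous, then every $\operatorname{Re}f_\psi$ is a centered Gaussian variable of variance $\frac12\|f_\psi\|_2^2$.*

**Proof.** *Part 1.* If $z^{k_i}\to\varphi$ uniformly on the support of $\sigma_f$, then $\widehat T^{k_i}f_\psi\to f_{\varphi\psi}$ in $L_2(\mu)$. Each $\widehat T^{k_i}f_\psi$ has the distribution of $f_\psi$, and (2) follows.

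*Part 2.* Let $\mathcal P$ be a partition of $\mathbb T$ into finitely many arcs of diameter at most $\delta$. For $\zeta\in\mathbb T^{\mathcal P}$ put
$$f^\zeta=\sum_{I\in\mathcal P}\zeta_If_I,\qquad V_{\mathcal P}=\sum_{I\in\mathcal P}|f_I|^2=\int|f^\zeta|^2\,d\zeta,$$
where $d\zeta$ is the Haar probability measure. We first show that
$$V_{\mathcal P}\to\|f\|_2^2\quad\text{in }L_1(\mu)\quad\text{as }\delta\to0.\tag{3}$$

Let $A_N=\frac1N\sum_{n=0}^{N-1}\widehat T^n$. For every $\zeta$, the process $(\widehat T^nf^\zeta)_n$ has the distribution of $(\widehat T^nf)_n$. Therefore
$$\bigl\|A_NV_{\mathcal P}-\|f\|_2^2\bigr\|_1\le\int\bigl\|A_N|f^\zeta|^2-\|f\|_2^2\bigr\|_1\,d\zeta=\bigl\|A_N|f|^2-\|f\|_2^2\bigr\|_1 .$$
The last expression does not depend on $\mathcal P$, and it tends to zero as $N\to\infty$ by ergodicity.

For $z_I\in I$ we have $\|\widehat Tf_I-z_If_I\|_2\le\delta\|f_I\|_2$. Hence $\|\widehat TV_{\mathcal P}-V_{\mathcal P}\|_1\le2\delta\|f\|_2^2$, and
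$$\|A_NV_{\mathcal P}-V_{\mathcal P}\|_1\le2N\delta\|f\|_2^2 .$$
Choosing first $N$ and then $\delta$, we get (3).

For complex numbers $a_I$, the multinomial formula gives
$$\int\Bigl|\sum_I\zeta_Ia_I\Bigr|^{2m}d\zeta=\sum_{\sum k_I=m}\Bigl(\frac{m!}{\prod k_I!}\Bigr)^2\prod_I|a_I|^{2k_I}\le m!\Bigl(\sum_I|a_I|^2\Bigr)^m .$$
The function $t\mapsto\min(t,L)$ is concave, so
$$\int\min(|f|^{2m},L)\,d\mu=\iint\min(|f^\zeta|^{2m},L)\,d\zeta\,d\mu\le\int\min(m!\,V_{\mathcal P}^m,L)\,d\mu .$$
Let $\delta\to0$, use (3), and then let $L\to\infty$.

*Part 3.* Take a refining sequence of partitions $\mathcal P_j$ into arcs with diameters tending to zero. Given $\varepsilon>0$, choose $j_0$ such that $\sigma_f(A)<\varepsilon^2$ for all $A\in\mathcal P_{j_0}$. Applying (3) to $f_A$, we obtain
$$\sum_{I\in\mathcal P_j,\ I\subset A}|f_I|^2\to\sigma_f(A)<\varepsilon^2$$
in measure. Thus $\max_{I\in\mathcal P_j}|f_I|\to0$ in measure.

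Put $J(t)=\int_{\mathbb T}\exp(it\operatorname{Re}z)\,d\lambda(z)$. Then $|J|\le1$ and $J(t)=1-t^2/4+O(t^4)$. Phase invariance and (3) give
$$\chi_f(1)=\int\prod_{I\in\mathcal P_j}J(|f_I|)\,d\mu\longrightarrow\exp\bigl(-\tfrac14\|f\|_2^2\bigr).$$
It remains to apply this to the functions $tf_\psi$, $t\in\mathbb R$. ∎

## 3. The case of limits on small parts of the spectrum

A probability measure on a Kronecker set has Fourier coefficients arbitrarily close to $1$ at large frequencies. To come close to mixing, we prescribe limits of powers only locally.

**Definition.** A compact set $K\subset\mathbb T$ is *locally Kronecker* if each finite subset of $K$ has a compact neighbourhood in $K$ that is a Kronecker set.

Such a set is independent. Indeed, suppose that $z_1^{n_1}\cdots z_k^{n_k}=1$ for distinct $z_i\in K$. Then $\prod\varphi(z_i)^{n_i}=1$ for all $\varphi\in C(\mathbb T,\mathbb T)$, so all $n_i$ vanish.

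In particular, $K$ contains no roots of unity. Cutting the circle at roots of unity, we can partition $K$ into finitely many compact sets of arbitrarily small diameter. By compactness, these are Kronecker sets once their diameters are small enough.

**Theorem 3.1.** *Let $T$ be an automorphism, not necessarily ergodic. If $\sigma_f$ is carried by a locally Kronecker set $K$, then $f$ is phase-invariant.*

**Proof.** Let $\mu=\int\mu_\omega\,d\omega$ be the ergodic decomposition. For almost every $\omega$ we have $f\in L_2(\mu_\omega)$. The corresponding spectral measures average to $\sigma_f$, so almost all of them are carried by $K$. For a trigonometric polynomial $\psi$, the number $\chi_f(\psi)$ is the average of the corresponding numbers for the measures $\mu_\omega$. By (1), the same holds for continuous $\psi$. We may therefore assume that $T$ is ergodic.

Let $K=K_1\sqcup\dots\sqcup K_r$ be a partition into Kronecker sets, and put $f_a=f_{K_a}$. By Theorem 2.1,
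$$\int|f_a|^{2m}d\mu\le m!\,\|f\|_2^{2m}\qquad(m\ge1).\tag{4}$$
We claim that
$$\int\prod_{a=1}^rf_a^{\,p_a}\,\overline{f_a}^{\,q_a}\,d\mu=0\quad\text{unless }p_a=q_a\text{ for all }a.\tag{5}$$

List the factors of this product as $g_1,\dots,g_s$. The spectral measure of $g_j$ is carried by a compact set $E_j$, which is $K_a$ if $g_j=f_a$ and $K_a^{-1}$ if $g_j=\overline{f_a}$. By (4) and Hölder's inequality, the numbers
$$\Lambda(z_1^{n_1}\cdots z_s^{n_s})=\int\prod_{j=1}^s\widehat T^{n_j}g_j\,d\mu$$
are bounded. They therefore define a distribution $\Lambda$ on $\mathbb T^s$.

For smooth $u_1,\dots,u_s$, expansion in Fourier series gives
$$\Lambda(u_1\otimes\dots\otimes u_s)=\int\prod_ju_j(\widehat T)g_j\,d\mu .$$
This is zero if some $u_j$ vanishes on $E_j$. Hence $\Lambda$ is supported in $E_1\times\dots\times E_s$. The invariance of $\mu$ gives $(z_1\cdots z_s-1)\Lambda=0$, so $\Lambda$ is also supported in $\{z_1\cdots z_s=1\}$.

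Suppose that these two sets have a common point. It gives a multiplicative relation between points of $K$. By independence, each point of $K$ enters this relation with total exponent zero. Adding the exponents of the points of $K_a$, we get $p_a=q_a$ for every $a$. In all other cases $\Lambda=0$, and (5) is proved.

By (5), the vectors $(f_1,\dots,f_r)$ and $(\zeta_1f_1,\dots,\zeta_rf_r)$ have the same mixed moments for all $\zeta_a\in\mathbb T$. By (4), they have finite exponential moments, so they have the same distribution. Thus (2) holds when $\varphi$ and $\psi$ are constant on each $K_a$. Letting the diameters of the $K_a$ tend to zero and using (1), we obtain (2) for all continuous $\varphi$ and $\psi$. ∎

Denote by $\mathcal R$ the set of Rajchman probability measures on $\mathbb T$. For any two probability measures put
$$d(\sigma,\tau)=\sup_{n\in\mathbb Z}|\widehat\sigma(n)-\widehat\tau(n)| .$$
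Let $F_N$ be the Fejér kernels. For $\sigma\in\mathcal R$ we have $d(\sigma*F_N,\sigma)\to0$.

**Theorem 3.2.** *For every $\sigma\in\mathcal R$ and $\varepsilon>0$ there is a probability measure $\tau$, carried by a locally Kronecker set, with $d(\sigma,\tau)<\varepsilon$.*

**Proof.** Put $\eta=\varepsilon/4$. Choose an absolutely continuous probability measure $\sigma_0$ with $d(\sigma,\sigma_0)<\eta$.

Let $\mathcal U$ be the countable set of continuous functions $u\colon\mathbb T\to[0,1]$ that are piecewise linear with rational breakpoints and rational values at them, when $\mathbb T$ is identified with $\mathbb R/\mathbb Z$. List all triples
$$(u,\varphi,\delta)\in\mathcal U\times\Phi\times\{1/2,1/3,\dots\}$$
in a sequence in which each occurs infinitely often. We construct absolutely continuous probability measures $\sigma_j$ with decreasing supports, and integers $0=M_0<M_1<\dots$.

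Let $(u,\varphi,\delta)$ be the $j$th triple. If $\int u\,d\sigma_{j-1}\ge\eta$, put $\sigma_j=\sigma_{j-1}$. Otherwise take a continuous function $b\ge0$ on $\mathbb T$, supported in $\{|z-1|\le\delta\}$, with $\int b\,d\lambda=1$. Consider the probability measures
$$d\sigma^{(k)}(z)=c_k\Bigl(1-u(z)+u(z)\,b\bigl(z^k\overline{\varphi(z)}\bigr)\Bigr)\,d\sigma_{j-1}(z),$$
where $c_k$ is the normalizing constant.

Approximating $b$ uniformly by trigonometric polynomials and using the Riemann–Lebesgue lemma, we see that
$$\int b(z^k\overline\varphi)\,w\,d\lambda\to\int w\,d\lambda\qquad(w\in L_1(\lambda),\ k\to\infty).$$
Consequently $c_k\to1$ and $\sigma^{(k)}\to\sigma_{j-1}$ weakly. Moreover, the total variation of $\sigma^{(k)}-\sigma_{j-1}$ is at most $2\int u\,d\sigma_{j-1}+o(1)$.

Put $\sigma_j=\sigma^{(k)}$, where $k$ is so large that $d(\sigma_j,\sigma_{j-1})<2\eta$ and
$$|\widehat\sigma_j(n)-\widehat\sigma_{j-1}(n)|\le\eta2^{-j}\tag{6}$$
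for $|n|\le M_{j-1}$. By construction,
$$|z^k-\varphi(z)|\le\delta\quad\text{on }\operatorname{supp}\sigma_j\cap\operatorname{int}\{u=1\}.\tag{7}$$

In either case, $\sigma_j$ and $\sigma_{j-1}$ are Rajchman. So we can choose $M_j>M_{j-1}$ such that (6) also holds for $|n|>M_j$ and
$$\frac1{2M_j+1}\sum_{|n|\le M_j}|\widehat\sigma_j(n)|^2<2^{-j}.\tag{8}$$
This completes the step.

For each $n$, inequality (6) can fail for at most one $j$, the one with $M_{j-1}<|n|\le M_j$. Hence $\sigma_j$ converges weakly to a probability measure $\tau$ with $d(\tau,\sigma_0)\le3\eta$. For $|n|\le M_j$ we have $|\widehat\tau(n)-\widehat\sigma_j(n)|\le\eta2^{-j}$. Together with (8) and Wiener's lemma, this shows that $\tau$ is continuous. Its support $K$ lies in the support of every $\sigma_j$.

Let $S\subset K$ be finite. Since $\tau(S)=0$, there are $u\in\mathcal U$ and a compact neighbourhood $F$ of $S$ with
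$$F\subset\operatorname{int}\{u=1\},\qquad\int u\,d\tau<\eta .$$
Then $\int u\,d\sigma_{j-1}<\eta$ for all large $j$. So for every $\varphi\in\Phi$ and every $\delta$, inequality (7) is arranged at some step with this $u$. Therefore $K\cap F$ is a Kronecker set. ∎

**Remarks.** (i) A finite union of Kronecker sets is a Helson set, by Varopoulos's union theorem. So for ergodic $T$ and continuous $\sigma_f$, Theorem 3.1 is covered by Parreau's theorem. The use of moments on an independent set also appears in [8]. We shall need the non-ergodic statement.

(ii) Modifying a measure in successive disjoint ranges of frequencies is a classical device in the theory of thin sets. See, for example, Körner [5].

## 4. The case of mixing

The space $(\mathcal R,d)$ is complete, and convergence in it implies weak convergence. The metric $d$ is the spectral counterpart of Tikhonov's metric on mixing automorphisms [11].

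**Theorem 4.1.** *There is a dense $G_\delta$ set $\mathcal G\subset\mathcal R$ with the following property. If $\sigma\in\mathcal G$, then for every automorphism $T$, every $f\in L_2(\mu)$ with $\sigma_f\ll\sigma$ is phase-invariant.*

The measures of Theorem 3.2 are not Rajchman. We show that all measures weakly close to one of them satisfy (2) approximately, with an error that does not depend on $T$ or $f$.

**Definition.** For $\varphi\in\Phi$, $\psi\in\Psi$ and a probability measure $\sigma$ on $\mathbb T$, put
$$D_{\varphi,\psi}(\sigma)=\sup|\chi_f(\varphi\psi)-\chi_f(\psi)| .$$
The supremum is taken over all automorphisms $T$ and all $f$ with $\sigma_f\le\sigma$.

**Lemma.** *Let $\tau$ be a probability measure carried by a locally Kronecker set. If probability measures $\sigma_k$ converge weakly to $\tau$, then $D_{\varphi,\psi}(\sigma_k)\to0$.*

**Proof.** Suppose not. After passing to a subsequence, we have automorphisms $T_k$, functions $f_k$ with $\sigma_{f_k}\le\sigma_k$, and $c>0$ such that
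$$|\chi_{f_k}(\varphi\psi)-\chi_{f_k}(\psi)|\ge c.\tag{9}$$
Let $\nu_k$ be the distribution of $(\widehat T_k^nf_k)_{n\in\mathbb Z}$ on $\mathbb C^{\mathbb Z}$. These measures are shift-invariant, and they are tight because $\|f_k\|_2\le1$. We may assume that they converge weakly to a shift-invariant probability measure $\nu$. Consider the shift on $(\mathbb C^{\mathbb Z},\nu)$, and let $f$ be the zero coordinate.

For a trigonometric polynomial $P$, the function $f_P$ is a finite linear combination of coordinates. It is therefore continuous on $\mathbb C^{\mathbb Z}$, and
$$\int|f_P|^2d\nu\le\liminf_k\int|f_P|^2d\nu_k\le\lim_k\int|P|^2d\sigma_k=\int|P|^2d\tau .$$
Taking $P=1$ gives $f\in L_2(\nu)$. The functions $|P|^2$ are uniformly dense among the nonnegative continuous functions on $\mathbb T$, so $\sigma_f\le\tau$. By Theorem 3.1, $f$ is phase-invariant.

The function $\exp(i\operatorname{Re}f_P)$ is bounded and continuous, so $\chi_{f_k}(P)\to\chi_f(P)$. All the spectral measures involved have mass at most $1$. By (1), the convergence extends from polynomials to all continuous functions on $\mathbb T$. Hence the left side of (9) tends to $|\chi_f(\varphi\psi)-\chi_f(\psi)|=0$, a contradiction. ∎

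**Proof of Theorem 4.1.** Fix $\varphi\in\Phi$, $\psi\in\Psi$ and $m\ge1$. Let $O_{\varphi,\psi,m}$ be the interior of $\{D_{\varphi,\psi}<1/m\}$ in the weak topology on all probability measures on $\mathbb T$. By the Lemma, it contains every probability measure carried by a locally Kronecker set. Its intersection with $\mathcal R$ is open in $(\mathcal R,d)$.

This intersection is also dense. Given $\sigma\in\mathcal R$ and $\varepsilon>0$, take $\tau$ from Theorem 3.2. The measures $\tau*F_N$ belong to $\mathcal R$ and converge weakly to $\tau$, so they lie in $O_{\varphi,\psi,m}$ for large $N$. Since $0\le\widehat F_N\le1$,
$$d(\tau*F_N,\sigma)\le d(\tau,\sigma)+d(\sigma*F_N,\sigma)<2\varepsilon$$
for large $N$.

By Baire's theorem,
$$\mathcal G=\mathcal R\cap\bigcap_{\varphi,\psi,m}O_{\varphi,\psi,m}$$
is a dense $G_\delta$ subset of $\mathcal R$. For $\sigma\in\mathcal G$ all the numbers $D_{\varphi,\psi}(\sigma)$ vanish. So every $f$ with $\sigma_f\le\sigma$ is phase-invariant.

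Finally, let $\sigma_f=w\sigma$ and put $A_k=\{w\le k\}$. The function $k^{-1/2}f_{A_k}$ has spectral measure at most $\sigma$, so $f_{A_k}$ is phase-invariant. Letting $k\to\infty$ and using (1), we see that $f$ is phase-invariant. ∎

From now on we fix $\sigma\in\mathcal G$. Let $\widetilde\sigma$ be its image under $z\mapsto z^{-1}$, and put
$$\rho=\tfrac12(\sigma+\widetilde\sigma).$$
These measures are Rajchman, and hence continuous.

**Theorem 4.2.** *The measures $\sigma$ and $\widetilde\sigma$ are mutually singular, and $\rho$ has the FS property. More generally, if $T$ is ergodic and $g\in L_2(\mu)$ is a real function with $\sigma_g\ll\rho$, then $(g\circ T^n)_{n\in\mathbb Z}$ is a centered Gaussian process.*

**Proof.** Suppose that the symmetric measure $\sigma\wedge\widetilde\sigma$ is nonzero. The real Gaussian process with this spectral measure provides a real function $f\ne0$ with $\sigma_f\le\sigma$. By phase invariance, $f$ and $if$ have the same distribution, which is impossible. Thus there is a Borel set $B$ with
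$$\sigma(B)=1,\qquad B\cap B^{-1}=\varnothing.\tag{10}$$

Let $T$ and $g$ be as in the statement, and put $f=g_B$. Since $g$ is real, $\overline f=g_{B^{-1}}$. Hence $g=2\operatorname{Re}f$, and $\sigma_f\ll\sigma$. Every finite real linear combination of the functions $g\circ T^n$ has the form $\operatorname{Re}f_P$, where $P$ is a trigonometric polynomial. It is centered Gaussian by Theorems 4.1 and 2.1. ∎

**Remark.** Let $r$ be any real covariance with $r(0)=1$ and $r(n)\to0$. Choosing $\sigma$ close to its spectral measure, we get a covariance $\widehat\rho$ that tends to zero and is uniformly as close to $r$ as we wish. Exactly one real ergodic stationary process, up to equality in distribution, has covariance $\widehat\rho$. This applies even when $r$ is the covariance of white noise.

## 5. On convolutions and spectral isomorphism

Let $G$ be the Gaussian automorphism with spectral measure $\rho$. It is the shift on $\mathbb R^{\mathbb Z}$ with the centered Gaussian measure of covariance $\widehat\rho$.

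We use two standard facts [1, Ch. 14]. First, $G$ is mixing because $\widehat\rho(n)\to0$. Second, $\widehat G$ is unitarily equivalent to the direct sum, over $k\ge0$, of the operators of multiplication by $z_1\cdots z_k$ on the symmetric functions in $L_2(\mathbb T^k,\rho^{\otimes k})$.

**Theorem 5.1.** *The mixing automorphism $G$ has the following properties.*

1. *Its spectrum is simple. In particular, $\rho^{*k}\perp\rho^{*l}$ for $k\ne l$.*
2. *It is determined by its spectrum. So is every finite Cartesian power $G^{\times m}$.*

**Proof.** *Part 1.* Let $Y$ be the space of finite subsets of $\mathbb T$. Give it the finite measure $\nu$ whose restriction to the $k$-element sets is the image of $\rho^{\otimes k}/k!$. Since $\rho$ is continuous, $\widehat G$ is equivalent to multiplication by
$$\pi(y)=\prod_{z\in y}z$$
on $L_2(Y,\nu)$. It suffices to show that the conditional measures of $\nu$ with respect to $\pi$ are point masses.

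Suppose that they are not. Then the relatively independent square of $\nu$ over $\pi$ gives positive mass to pairs $(y,y')$ with $y\ne y'$ and $\pi(y)=\pi(y')$.

Take $B$ as in (10). Almost every $y$ lies in $B\cup B^{-1}$ and contains no pair $z,z^{-1}$. Such a set is determined by the function
$$e_y(z)=1_y(z)-1_y(z^{-1}),\qquad z\in B,$$
and $\pi(y)=\prod_{z\in B}z^{e_y(z)}$. For our pairs, $e=e_y-e_{y'}$ is a nonzero function with finite support, and $\prod z^{e(z)}=1$.

There are countably many ways to choose disjoint arcs $A_1,\dots,A_k$ with rational endpoints and nonzero integers $n_1,\dots,n_k$. For one such choice there is a set $\Omega$ of pairs, of positive measure, on which
$$\operatorname{supp}e=\{x_1,\dots,x_k\},\qquad x_i\in A_i,\qquad e(x_i)=n_i .$$
Normalize the measure on $\Omega$. If $N\subset B$ and $\sigma(N)=0$, then almost every $y$ and $y'$ avoid $N\cup N^{-1}$. Hence the distribution of each $x_i$ is absolutely continuous with respect to $\sigma$.

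The vector $x(\omega)=(x_1(\omega),\dots,x_k(\omega))$ belongs to the compact group
$$H=\{\zeta\in\mathbb T^k:\ \zeta_1^{n_1}\cdots\zeta_k^{n_k}=1\}.$$
Give $H$ its Haar measure, and consider on $\Omega\times H$
$$T(\omega,\zeta)=(\omega,x(\omega)\zeta),\qquad f(\omega,\zeta)=\zeta_1+\dots+\zeta_k .$$
The spectral measure of the function $\zeta_i$ is the distribution of $x_i$, which is carried by $A_i$. Thus $\sigma_f\ll\sigma$ and $f_{A_i}=\zeta_i$. In particular, $\prod_if_{A_i}^{\,n_i}=1$.

By Theorem 4.1, multiplying $f_{A_1}$ by any $c\in\mathbb T$ does not change the joint distribution of $f_{A_1},\dots,f_{A_k}$. This gives $c^{n_1}=1$ for all $c\in\mathbb T$, a contradiction.

*Part 2.* By part 1, the operator $\widehat G^{\otimes m}$ has multiplicity $m^k$ on the spectral type $\rho^{*k}$, $k\ge0$. So its multiplicity function is finite almost everywhere.

Let $\widehat S$ be unitarily equivalent to $\widehat G^{\otimes m}$. Then $S$ is ergodic. Since $\sigma\ll\rho$, there are functions $f_1,\dots,f_m$ with spectral measure $\sigma$ whose cyclic subspaces under $\widehat S$ are mutually orthogonal. Let $L$ be the sum of these subspaces.

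Every $h\in L$ has $\sigma_h\ll\sigma$. By Theorems 4.1 and 2.1, $\operatorname{Re}h$ is centered Gaussian with variance $\frac12\|h\|_2^2$. The variables $\operatorname{Re}h$, $h\in L$, are therefore jointly Gaussian, and polarization gives
$$\int\operatorname{Re}h\,\operatorname{Re}h'\,d\mu=\tfrac12\operatorname{Re}\langle h,h'\rangle .$$
It follows that the $m$ processes
$$\bigl(\sqrt2\operatorname{Re}f_j\circ S^n\bigr)_{n\in\mathbb Z},\qquad j=1,\dots,m,$$
are independent and Gaussian, each with covariance $\operatorname{Re}\widehat\sigma=\widehat\rho$. They generate a factor of $S$ isomorphic to $G^{\times m}$.

The restriction of $\widehat S$ to the $L_2$-space of this factor is unitarily equivalent to $\widehat S$ itself. Multiplicity functions add under orthogonal sums, and here they are finite almost everywhere. So the orthogonal complement of this $L_2$-space is zero. The factor is the whole system, and $S$ is isomorphic to $G^{\times m}$. ∎

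**Theorem 5.2.** *There is a mixing flow $(G_t)$ with simple spectrum such that every measure-preserving flow spectrally isomorphic to $(G_t)$ is isomorphic to it.*

**Proof.** Lift $\sigma$ and $\rho$ to measures $\sigma'$ and $\rho'$ on $(-\pi,\pi)$ by means of $z=e^{ix}$. Let $(G_t)$ be the Gaussian flow with spectral measure $\rho'$. The functions $e^{inx}$, $n\in\mathbb Z$, span $L_2(\rho')$, so $G_1$ is isomorphic to $G$. Hence the flow is mixing and has simple spectrum.

Let $(S_t)$ be spectrally isomorphic to $(G_t)$. Choose $f$ whose spectral measure for the flow $(S_t)$ is $\sigma'$. Its spectral measure for the ergodic automorphism $S_1$ is $\sigma$, and
$$f\circ S_t=\psi_t(\widehat S_1)f,\qquad \psi_t(e^{ix})=e^{itx}\quad(|x|<\pi).$$
As in the preceding proof, $(\sqrt2\operatorname{Re}f\circ S_t)_{t\in\mathbb R}$ is a Gaussian process with spectral measure $\rho'$. By Theorem 5.1 and its proof, the values of this process at integer times already generate the whole $\sigma$-algebra. Thus $(S_t)$ is isomorphic to $(G_t)$. ∎

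**Remarks.** (i) All the measures $\rho^{*k}$ are singular. Otherwise $\rho^{*k}\ge w\lambda$ for some $k$ and some bounded symmetric function $w\ge0$ with $\int w\,d\lambda>0$. The function $w*w$ is continuous and positive at $1$, so its high convolution powers are positive everywhere. Then $\lambda\ll\rho^{*2kj}$ for all large $j$, contrary to Theorem 5.1. In particular, $\widehat\rho$ lies in no $\ell^p$ with $p<\infty$, so its decay cannot be polynomial. The category argument gives no explicit rate of decay.

(ii) We also obtain an obstruction, within the mixing class, for the problem of realizing unitary operators by automorphisms [2]. If the maximal spectral type of an ergodic automorphism dominates $\rho$, then this automorphism has $G$ as a factor. Its spectral type therefore dominates $\rho*\rho$, which is singular to both $\rho$ and $\lambda$. So $\rho+\lambda$ is a symmetric Rajchman measure of full support that is not the maximal spectral type of any ergodic automorphism on the functions of zero mean, whatever the multiplicity function.
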